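\documentclass[11pt]{article}
\usepackage{fullpage,amssymb,amsmath,amsthm,palatino,mdframed}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{algorithm}[theorem]{Algorithm}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newcommand{\eps}{\varepsilon}
\newcommand{\ASD}{\mathrm{ASD}}
\newcommand{\NC}{\mathrm{NC}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{\bf Spectral Decomposition in Deterministic $\NC^{(2)}$\\ with Nearly Matrix Multiplication Work}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Ben-Or and Eldar gave a randomized, logarithmically stable algorithm that approximately diagonalizes a Hermitian matrix in $O(\log^2 n)$ parallel time with about $n^{\omega+1}$ Boolean operations. They conjectured that the exponent can be lowered to $\omega$. Later algorithms reach this exponent, but without the bound on parallel time.

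We obtain both bounds at once, and without randomness. For every $\eps>0$, any Hermitian matrix can be diagonalized to inverse polynomial accuracy by a deterministic Boolean circuit of depth $O(\log^2 n)$ and size $O(n^{\omega+\eps})$ that works with $O(\log n)$-bit numbers. The same holds for the diagonalization and the Schur form of every complex matrix with a polynomially conditioned eigenbasis. After one random perturbation of the input, it holds for all complex matrices. The main tool is a deterministic construction of an orthonormal basis for the range of a projector, which takes only a constant number of parallel rounds of Newton iterations.
\end{abstract}

\section{Introduction}

\subsection{General}

A matrix with polynomial condition number can be inverted by $O(\log n)$ consecutive matrix products on numbers of $O(\log n)$ bits \cite{PR85}. This computation is deterministic, has Boolean depth $O(\log^2 n)$, and costs little more than one product. We ask whether the eigen-problem can be solved with the same resources. Accuracy is measured by backward error, so nothing is assumed about the spacing of the eigenvalues.

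\begin{definition}
\textbf{Approximate Spectral Decomposition} - $\ASD(A,\delta)$

\noindent
Given a Hermitian $n\times n$ matrix $A$ with $\|A\|\le1$, find an $n\times n$ matrix $V$ and a real diagonal matrix $\Lambda$ such that
$$
\|A-V\Lambda V^H\|\le\delta \qquad\text{and}\qquad \|V^HV-I\|\le\delta .
$$
\end{definition}

These inequalities imply $\|AV-V\Lambda\|=O(\delta)$. So, up to a constant factor in $\delta$, the normalized columns of $V$ are an $\ASD$ in the sense of Ben-Or and Eldar \cite{BE18}.

We count the size and depth of uniform Boolean circuits of bounded fan-in. An algorithm is called \emph{log-stable} if it returns a valid answer when run on numbers of $O(\log(n/\delta))$ bits. The exponent of matrix multiplication is denoted by $\omega$.

The main theorem of \cite{BE18} solves $\ASD(A,\delta)$, for $\delta=1/\poly(n)$, by log-stable randomized circuits of depth $O(\log^2 n)$ and size $\tilde O(n^{\omega+1})$.\footnote{Since $\omega$ is an infimum, bounds of the form $n^\omega$ in the literature stand for $n^{\omega+\eps}$ with any fixed $\eps>0$. In our own statements we write the $\eps$.} That paper asks whether the work can be brought down to $n^\omega$, and whether fewer than $\tilde O(n^2)$ random bits suffice.

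\subsection{Main Contribution}

We remove the extra factor of $n$ and all of the randomness, and keep the depth.

\begin{mdframed}
\begin{theorem}\label{thm:main}
Fix $\eps>0$. For $n\ge2$, $b\ge1$ and $\delta=2^{-b}$, the problem $\ASD(A,\delta)$ is solved by deterministic circuits of
$$
\text{depth } O\big((b+\log n)\log(nb)\big)
\qquad\text{and size } O\big(n^{\omega+\eps}\,b^{1+\eps}\big),
$$
which store matrix entries to $b+O(\log(nb))$ bits. In particular, for $\delta=1/\poly(n)$ the problem has a log-stable $\NC^{(2)}$ algorithm of Boolean complexity $O(n^{\omega+\eps})$.
\end{theorem}
\end{mdframed}

The input need not be Hermitian. Call $A$ \emph{$\kappa$-diagonalizable} if $A=X\Lambda X^{-1}$ with $\Lambda$ diagonal and $\|X\|\|X^{-1}\|\le\kappa$. Repeated eigenvalues are allowed, and normal matrices have $\kappa=1$.

\begin{mdframed}
\begin{theorem}\label{thm:general}
Fix $\eps>0$, let $0<\delta\le1/2$ and $\kappa\ge1$, and put $N=n\kappa/\delta$. There are deterministic circuits of depth $O(\log^2N)$ and size $O(n^\omega N^\eps)$, working with $O(\log N)$-bit numbers, that compute for every $\kappa$-diagonalizable $n\times n$ matrix $A$ with $\|A\|\le1$:
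\begin{enumerate}
\item a matrix $V$ and a diagonal $D$ with $\|A-VDV^{-1}\|\le\delta$ and $\|V\|,\|V^{-1}\|\le(1+\delta)\kappa$;
\item a matrix $Q$ and an upper triangular $T$ with $\|A-QTQ^H\|\le\delta$ and $\|Q^HQ-I\|\le\delta$.
\end{enumerate}
\end{theorem}
\end{mdframed}

\begin{corollary}\label{cor:all}
For an arbitrary complex matrix with $\|A\|\le1$, both decompositions are computed with probability at least $1-1/n$ by randomized circuits. These have the depth, size and precision of Theorem \ref{thm:general} with $N=n/\delta$, and $\|V\|,\|V^{-1}\|\le\poly(n/\delta)$.
\end{corollary}

\subsection{Overview of the Algorithm}

Take $A$ Hermitian and $\delta=1/\poly(n)$. One inversion, or one evaluation of the matrix sign function, already has depth $\log^2 n$. We can therefore afford only a constant number of them in sequence. However, we can afford $k=n^{\gamma}$ of them side by side, for a small constant $\gamma$. So every stage of the algorithm must gain a factor of $k$ in some polynomially bounded quantity. In return, a stage may lose a polynomial factor in conditioning. We use this principle three times.

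\paragraph{Splitting.} We cut the spectrum at $k$ roughly equidistant points and restrict $A$ to the resulting invariant subspaces. Each restriction has a spectrum that is narrower by a factor of about $k$. After constantly many levels, every block is within $\delta$ of a scalar matrix.

\paragraph{Finding gaps.} The cuts must avoid the eigenvalues. We count eigenvalues approximately in $k$ subintervals and move into the least crowded one. After constantly many rounds the current interval is empty.

\paragraph{Finding bases.} To restrict $A$ we need an orthonormal basis for the range of a projector $\Pi$. The usual methods are multiplication by a random matrix, and pivoting, which is sequential. We instead diagonalize a perturbation of $2\Pi-I$ by a \emph{congruence}. The columns with positive pivots then project to a well-conditioned basis of the range.

The congruence comes from block elimination with $k$ blocks. Eliminating the blocks one at a time would take $k$ rounds and could lose a factor exponential in $k$. But one small scalar shift, found by the gap search, makes all $k$ leading block submatrices well conditioned together. The whole elimination can then be read off from their $k$ inverses. What remains are $k$ independent problems of order $n/k$.

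\medskip
For non-normal matrices we need one more idea, since we must count the eigenvalues near a line that may pass through some of them. We reduce this count to a count for a Hermitian matrix (Claim \ref{cl:probe}).

\subsection{Prior Art}

The table is for $\delta=1/\poly(n)$, and omits factors $n^\eps$ from the work. A dash means that we know of no $O(\log^2 n)$ bound on the depth of that algorithm.

\begin{center}\small
\begin{tabular}{|l|l|l|l|l|l|}
\hline
 & Input & Work & Depth & Precision & Deterministic\\ \hline
Ben-Or, Eldar \cite{BE18} & Hermitian & $n^{\omega+1}$ & $O(\log^2n)$ & $O(\log n)$ & no\\ \hline
Banks et al.\ \cite{BGKS23} & any & $n^\omega$ & -- & $O(\log^5 n)$ & no\\ \hline
Shah \cite{Sha25} & Hermitian & $n^\omega$ & -- & $O(\log n)$ & no\\ \hline
Sobczyk \cite{Sob25} & Hermitian & $n^\omega$ & -- & exact & yes\\ \hline
Colbrook \cite{Col26a} & any & $n^3$ & -- & $O(\log n)$ & no\\ \hline
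Colbrook \cite{Col26b} & any & $n^3$ & -- & exact & yes\\ \hline
Theorems \ref{thm:main}, \ref{thm:general} & $\kappa=\poly(n)$ & $n^\omega$ & $O(\log^2n)$ & $O(\log n)$ & yes\\ \hline
Corollary \ref{cor:all} & any & $n^\omega$ & $O(\log^2n)$ & $O(\log n)$ & no\\ \hline
\end{tabular}
\end{center}

Sobczyk also gives a deterministic finite-precision algorithm with $n^\omega$ work for the eigenvalues alone. The algorithm of \cite{Col26a} computes a Schur form. Reif \cite{Rei05} computes triangular factorizations in $O(\log^2 n)$ arithmetic depth, but on integers of $\Omega(n)$ bits.

\subsubsection{Comparison to spectral bisection}

Dividing the spectrum with the sign function goes back to Beavers and Denman \cite{BD74} and Roberts \cite{Rob80}. The closest algorithms to ours are the randomized versions in \cite{DDH07,BGKS23,Sha25}. They have logarithmically many levels, and each level runs a sign iteration and a QR factorization. Even if the QR factorization were free, a direct parallel implementation would have depth $\log^3 n$.

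Several of our ingredients are known. Measuring progress by the width of the spectrum is done in \cite{BDD10,Sha25}. Pandey, Kenney and Laub \cite{PKL90} evaluate high-order sign iterations in parallel through partial fractions. The block matrix in Claim \ref{cl:probe} is the Hamiltonian of a Riccati equation, as in \cite{Rob80}. The step in Section \ref{sec:high} is a first-order correction of the kind used in iterative refinement \cite{OA18}. The perturbation estimate behind Corollary \ref{cor:all} follows Banks, Kulkarni, Mukherjee and Srivastava \cite{BKMS21}. Our contribution is to find the cuts and the bases deterministically in a constant number of rounds.

\subsection{Open Questions}

\begin{enumerate}
\item Can Corollary \ref{cor:all} be made deterministic? We have not been able to do this. By Theorem \ref{thm:general} it suffices to find, within the same resources, a nearby matrix that is $\poly(n/\delta)$-diagonalizable. Such a matrix is found in \cite{Col26b}, sequentially and in exact arithmetic.
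\item Can the overhead $n^\eps$ over a given multiplication algorithm be made polylogarithmic at depth $O(\log^2n)$? Our constants grow rapidly as $\eps\to0$, and we make no practical claims.
\item Can the depth in Theorem \ref{thm:main} be made polylogarithmic in $b$ at the same size? The dependence on $n$ looks harder to improve. An $\ASD$ of a graph Laplacian decides connectivity, for which we know no circuits of depth $o(\log^2n)$.
\end{enumerate}

\tableofcontents

\section{Preliminaries}

\subsection{Notation}

We write $\|X\|$ for the operator norm, $\|X\|_F$ for the Frobenius norm, $X^H$ for the adjoint and $\ii$ for the imaginary unit. A scalar added to a matrix stands for that multiple of $I$. Eigenvalues are counted with multiplicity. If $Y=\sum_j s_ju_jv_j^H$ is a singular value decomposition with all $s_j>0$, the \emph{polar factor} of $Y$ is $\sum_j u_jv_j^H$. For an invertible Hermitian matrix this is its sign. An eigenbasis $X$ of a $\kappa$-diagonalizable matrix is always scaled so that its singular values lie in $[1,\kappa]$.

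We fix a constant $0<\gamma<1$ and use three parameters:
\begin{itemize}
\item a size parameter $N\ge n$, which we may assume to exceed any given constant;
\item the branching factor $k$, the least power of two with $k\ge\max\{16,N^\gamma\}$;
\item the precision $t$, with $\log N\le t\le N^2$.
\end{itemize}
A quantity is \emph{moderate} if it is at most $N^c$, where the constant $c$ is known in advance. A matrix is moderate if its norm is. A \emph{short} number is a dyadic rational with $O(\log N)$ bits. The constants in the conclusion of a statement may depend on $\gamma$ and on the constants in its hypothesis. Note that $k^s$ exceeds any given moderate quantity for some constant $s$.

\subsection{Definitions}

\subsubsection{Complexity}

\begin{fact}\label{fact:mm}
Two $n\times n$ matrices with $O(t)$-bit integer entries can be multiplied exactly in depth $O(\log N)$ and size $n^{\omega+\gamma}\,t\log^{O(1)}N$.
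\end{fact}

\begin{proof}
This is standard. The exponent $\omega$ is the same over $\mathbb Q$ and $\mathbb C$ \cite[Chapter 15]{BCS97}. Fix a rational bilinear algorithm of exponent at most $\omega+\gamma$, and clear its denominators, so that it computes $d$ times the product. Apply it recursively for $\ell=O(\log n)$ levels. All integers have $O(t)$ bits. The linear combinations at each level have constant depth in carry-save form. The products at the leaves have depth $O(\log t)$ and size $t\log^{O(1)}t$ \cite{SS71}. Finally, multiply by a precomputed approximation of $d^{-\ell}$ and round.
\end{proof}

We store real and imaginary parts in fixed point, with $t$ fractional bits and $O(\log N)$ integer bits. The input is read to this precision.

A \emph{layer of width $w$} consists of $O(w)$ simultaneous operations on arrays of order $O(n)$. Each operation is either a matrix product, computed exactly and then rounded, or bookkeeping: entrywise sums, products and comparisons, masks, adjoints and row sums. Selecting and concatenating columns takes products with $0/1$ matrices, whose entries are found by comparing prefix sums. By Fact \ref{fact:mm}, a layer has
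\begin{equation}\label{eq:layer}
\text{depth } O(\log N)\qquad\text{and size } w\,n^{\omega+\gamma}\,t\log^{O(1)}N .
\end{equation}

\subsubsection{Stable Computation}

A \emph{task} specifies a set of exact inputs and, for each of them, a set of valid exact outputs.

\begin{definition}\label{def:fast}
\textbf{Fast routine}

\noindent
A fast routine of width $w$ for a task is a sequence of $O(\log N)$ layers of width $w$ with the following property, for some constant $c$. Let $2^{-t}\le\zeta\le N^{-c}$, and let the routine receive data within $\zeta$ of an exact input. Then its result is within $N^c\zeta$ of some valid output for that exact input. Integers, partitions and short numbers are received and returned exactly.
\end{definition}

A composition of constantly many fast routines is a fast routine. Running $w'$ routines of width $w$ side by side gives width $ww'$. The product of two moderate matrices has a fast routine, and so does a sum of $O(k)$ of them. We can therefore describe algorithms in terms of exact matrices, provided that only constantly many fast routines are called in sequence.

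\begin{fact}\label{fact:blocks}
The routines below can be applied to all diagonal blocks of a block diagonal matrix of order $n$ at once. The number of layers and the width are the same as for one matrix of order $n$, even if the partition is part of the input.
\end{fact}

\begin{proof}
For a block of order $m$, pad every smaller or rectangular matrix to order $m$. We pad with zeros, or with an identity block if the matrix is to be inverted. A matrix of order $2m$ is a $2\times2$ array of such matrices. Store the direct sum over all blocks. Sums and products then act blockwise. A scalar belonging to a block is repeated along that block, and traces are masked sums. Iteration counts are fixed in terms of $N$, so they are the same for all blocks.
\end{proof}

\subsection{Some basic facts}

The following are the classical Newton and Newton--Schulz iterations; compare \cite{PR85,Sha25}.

\begin{lemma}\label{lem:newton}
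The following tasks have fast routines of width $1$.
\begin{enumerate}
\item[(a)] Compute $B^{-1}$, where $B$ and $B^{-1}$ are moderate.
\item[(b)] Compute the polar factor of a moderate $Y$ whose nonzero singular values have moderate reciprocals.
\item[(c)] Given a moderate Hermitian $B$ with eigenvalues $\lambda_i$, and short numbers $x$ and $r>0$, find an integer $\nu(x,r)$ with
$$
\#\{i:\lambda_i\le x-r\}\ \le\ \nu(x,r)\ \le\ \#\{i:\lambda_i<x+r\}.
$$
\end{enumerate}
\end{lemma}

\begin{proof}
Let $R$ be a moderate power of two that bounds the norm of the matrix in question.

(a) Put $Z_0=B^H/R^2$ and $Z_{j+1}=2Z_j-Z_jBZ_j$. Then $I-Z_jB=(I-B^HB/R^2)^{2^j}$, and $\|Z_jB\|,\|BZ_j\|\le1$. Since $t\le N^2$, we have $\|Z_j-B^{-1}\|\le2^{-t}$ for some $j=O(\log N)$. An error $E$ in $Z_j$ becomes $2E-EBZ_j-Z_jBE-EBE$, which has norm at most $5\|E\|$ while $\|B\|\|E\|\le1$. Rounding and the error in $B$ add a moderate multiple of $\zeta$ per step. As $5^j$ is moderate, the final error is a moderate multiple of $\zeta$.

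(b) Put $Y_0=Y/R$ and $Y_{j+1}=(3Y_j-Y_jY_j^HY_j)/2$. This applies $p(s)=(3s-s^3)/2$ to the singular values. The polynomial $p$ maps $[0,1]$ to itself, fixes $0$, and satisfies
$$
1-p(s)^2=(1-s^2)^2(1-s^2/4)\le(1-s^2)^2 .
$$
After $j$ steps, a singular value $s$ of $Y_0$ has moved to within $\exp(-2^js^2)$ of $1$. So $O(\log N)$ steps suffice. The iteration map is $8$-Lipschitz on matrices of norm at most $2$, and $8^j$ is moderate.

(c) Run the iteration of (b) on $(x-B)/R$. After $O(\log N)$ steps the exact iterate is $f(B)$, where $|f|\le1$ on the spectrum. Moreover $f(\lambda_i)$ is within $2^{-t}$ of $1$ if $\lambda_i\le x-r$, and within $2^{-t}$ of $-1$ if $\lambda_i\ge x+r$. The Lipschitz bound in (b) holds whatever the small singular values are. So the computed value of $\frac12\re\tr(I+f(B))$ is within $1/4$ of the required range. Round it to the nearest integer.
\end{proof}

\section{Finding a Gap}

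Let $\Sigma$ be a multiset of reals, of moderate cardinality, that is determined by the exact input.

\begin{definition}
\textbf{Probe}

\noindent
Let $\beta\ge2$ be a moderate power of two. A probe for $\Sigma$ is a fast routine that takes short numbers $x$ and $r>0$, and returns an integer $\nu$ with
$$
|\Sigma\cap(x-r/\beta,\,x+r/\beta)|\ \le\ \nu\ \le\ |\Sigma\cap(x-r,\,x+r)| .
$$
\end{definition}

By Lemma \ref{lem:newton}(c), the spectrum of a moderate Hermitian matrix has a probe of width $1$ with $\beta=2$, namely
\begin{equation}\label{eq:probe}
\nu(x+3r/4,\,r/4)-\nu(x-3r/4,\,r/4).
\end{equation}
Adding up such probes gives a probe of width $k$ for the union of the spectra of $k$ such matrices.

\begin{lemma}\label{lem:gap}
Suppose $\Sigma$ has a probe of width $w$. There is a fast routine of width $kw$ that takes a nonempty open interval $J$ with short endpoints, and returns a short $\theta\in J$ such that $1/\mathrm{dist}(\theta,\Sigma)$ is moderate.
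\end{lemma}

\begin{proof}
Cut $J$ into $k$ disjoint open intervals $(x_i-r,x_i+r)$ with $r=|J|/(2k)$, and probe them all. The answers add up to at most $|\Sigma\cap J|$. Take the first index $i$ with the smallest answer, and replace $J$ by $(x_i-r/\beta,x_i+r/\beta)$. The new interval contains at most $|\Sigma\cap J|/k$ points of $\Sigma$. It is shorter by a factor $k\beta$, and its endpoints are short.

Repeat this $s$ times, where $s$ is a constant with $k^s>|\Sigma|$. The last interval does not meet $\Sigma$. Its midpoint is at distance at least $|J|/(2(k\beta)^s)$ from $\Sigma$, where $|J|$ is the original length.
\end{proof}

\section{Orthonormal Bases without Pivoting}

This section proves our main technical tool.

\begin{mdframed}
\begin{theorem}\label{thm:basis}
There is a fast routine of width $k^2$ that takes an orthogonal projector $\Pi$, and returns its rank and an orthonormal basis of its range.
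\end{theorem}
\end{mdframed}

\subsection{Diagonalization by Congruence}

\begin{lemma}\label{lem:step}
There is a fast routine of width $k^2$ for the following task. Given a moderate Hermitian $G$ of order $m$ and a short $\xi>0$, find a short $\theta\in[0,\xi]$, a unit upper triangular $Y$, and
$$
S=Y^H(G-\theta)Y,
$$
such that $S$ is block diagonal with blocks of order at most $\lceil m/k\rceil$, and $Y,Y^{-1},S,S^{-1}$ are moderate. If it is promised that $G\succeq\mu I$ with $1/\mu>0$ moderate, we can take $\theta=0$, and then $S\succeq\mu I$.
\end{lemma}

\begin{proof}
Divide the indices into $p\le k$ consecutive groups of size at most $\lceil m/k\rceil$. Let $G_j$ be the principal submatrix on the first $j$ groups. Apply Lemma \ref{lem:gap} to the union of the spectra of $G_1,\dots,G_p$, with $J=(0,\xi)$. This gives a single $\theta$ such that the matrices $M_j=G_j-\theta$ have inverses with a common moderate bound. Compute these inverses in parallel. Write
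$$
M_j=\begin{pmatrix}M_{j-1}&C_j\\ C_j^H&E_j\end{pmatrix},
\qquad S_j=E_j-C_j^HM_{j-1}^{-1}C_j ,
$$
where $M_0$ is empty. Let $Y$ be the unit upper triangular matrix whose $j$-th block column is
$$
\begin{pmatrix}-M_{j-1}^{-1}C_j\\ I\\ 0\end{pmatrix}.
$$
Each block column involves only one inverse, so $Y$ is moderate.

The matrix $(G-\theta)Y$ is block lower triangular with diagonal blocks $S_j$. The same is then true of $S=Y^H(G-\theta)Y$. Since $S$ is Hermitian, $S=\bigoplus_jS_j$. Now $S_j^{-1}$ is the last diagonal block of $M_j^{-1}$, so $S^{-1}$ is moderate. Hence $Y^{-1}=S^{-1}Y^H(G-\theta)$ is moderate too.

If $G\succeq\mu I$ then $0\prec G_j^{-1}\preceq\mu^{-1}I$ for every $j$. No shift is needed, and $0\prec S_j^{-1}\preceq\mu^{-1}I$.
\end{proof}

\begin{lemma}\label{lem:congruence}
There is a fast routine of width $k^2$ that takes a moderate Hermitian $H$, and returns a unit upper triangular $Z$ and a real diagonal $\Delta$ such that $Z,Z^{-1},\Delta,\Delta^{-1}$ are moderate and
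$$
Z^H(H-F)Z=\Delta\qquad\text{for some Hermitian $F$ with }\|F\|\le1/2 .
$$
If $H$ is promised to be positive definite with a moderate inverse, we can take $F=0$.
\end{lemma}

\begin{proof}
Let $s\ge1$ be a constant with $k^s\ge n$. Put $H_0=H$ and $Z_0=I$. At stage $\ell=0,\dots,s-1$ we have a moderate block diagonal $H_\ell$, with blocks of order at most $\lceil n/k^\ell\rceil$. We also have a moderate bound $K_\ell$ on $\|Z_\ell\|$ and $\|Z_\ell^{-1}\|$, known in advance.

Apply Lemma \ref{lem:step} to all blocks of $H_\ell$, with a short $\xi_\ell\le1/(2sK_\ell^2)$. Collect the shifts in a diagonal matrix $\Theta_\ell$ and the triangular factors in a block diagonal matrix $Y_\ell$. Put
$$
H_{\ell+1}=Y_\ell^H(H_\ell-\Theta_\ell)Y_\ell,\qquad Z_{\ell+1}=Z_\ell Y_\ell .
$$
There are constantly many stages, so all bounds stay moderate. The matrix $\Delta=H_s$ is diagonal. By induction it equals $Z_s^H(H-F)Z_s$, where
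$$
F=\sum_{\ell<s}(Z_\ell^{-1})^H\Theta_\ell Z_\ell^{-1},\qquad \|F\|\le\sum_{\ell<s}K_\ell^2\xi_\ell\le1/2 .
$$
In the positive definite case every $\Theta_\ell$ is zero.
\end{proof}

\subsection{Proof of Theorem \ref{thm:basis}}

\begin{proof}
Let $\Pi$ have order $m$. Apply Lemma \ref{lem:congruence} to $H=2\Pi-I$. Since $\Delta^{-1}$ is moderate, the signs of the $\Delta_{ii}$ are read correctly from the computed values. Let $Z_+$ consist of the columns of $Z$ with $\Delta_{ii}>0$, and $Z_-$ of the other columns.

If $x$ is in the range of $Z_+$ then $x^H(H-F)x\ge0$. Therefore
$$
2\|\Pi x\|^2-\|x\|^2=x^HHx\ge-\|x\|^2/2,\qquad\text{that is,}\qquad\|\Pi x\|\ge\|x\|/2 .
$$
In the same way, $\|(I-\Pi)x\|\ge\|x\|/2$ on the range of $Z_-$. So $Z_+$ has at most $\operatorname{rank}\Pi$ columns, and $Z_-$ has at most $m-\operatorname{rank}\Pi$. Together they have $m$ columns, so both bounds are attained.

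Hence the columns of $\Pi Z_+$ are a basis of the range of $\Pi$. The singular values of $\Pi Z_+$ lie between $1/(2\|Z^{-1}\|)$ and $\|Z\|$. Its polar factor is an orthonormal basis of the same range, and Lemma \ref{lem:newton}(b) computes it.
\end{proof}

\section{A Splitting Algorithm}

In this section $B$ is moderate and $\kappa$-diagonalizable, with $\kappa$ moderate. Let $\Sigma$ be the multiset of real parts of its eigenvalues, and assume $\Sigma\subseteq[-1,1]$. Put $a_j=-1+2j/k$ for $0\le j\le k$.

\begin{mdframed}
\begin{algorithm}\textbf{${\rm Split}(B)$}
\begin{enumerate}
\item \textbf{Find gaps:} For $1\le j\le k$, find $\theta_j\in(a_{j-1},a_j)$ far from $\Sigma$, by Lemma \ref{lem:gap}.
\item \textbf{Project:} Compute the spectral projector $L_j$ of $B$ for the half-plane $\re z<\theta_j$. Put $L_0=0$, $L_{k+1}=I$, and $P_j=L_{j+1}-L_j$ for $0\le j\le k$.
\item \textbf{Orthogonalize:} Compute $\Pi_j=P_j(P_j+P_j^H-I)^{-1}$.
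\item \textbf{Find bases:} Compute an orthonormal basis $V_j$ of the range of $\Pi_j$, by Theorem \ref{thm:basis}.
\item \textbf{Restrict:} Return $V=(V_0\,|\cdots|\,V_k)$ and the blocks $B_j=V_j^HBV_j$, some of which may be empty.
\end{enumerate}
\end{algorithm}
\end{mdframed}

\begin{mdframed}
\begin{theorem}\label{thm:split}
${\rm Split}$ is a fast routine of width $k^3$. Its exact outputs satisfy $V_j^HV_j=I$ and $V^{-1}BV=\bigoplus_jB_j$. The blocks $B_j$ are $\kappa$-diagonalizable and have disjoint spectra. Every eigenvalue of $B_j$ has real part within $2/k$ of $a_j$. If $B$ is Hermitian, then $V$ is unitary.
\end{theorem}
\end{mdframed}

\begin{proof}
\textbf{Correctness:}
Step 3 is the Kerzman--Stein formula \cite{KS78}. Indeed, if $P^2=P$ then
$$
(P+P^H-I)^2=I+(P-P^H)(P-P^H)^H\succeq I ,
$$
so $\|(P+P^H-I)^{-1}\|\le1$. The orthogonal projector $\Pi$ onto the range of $P$ satisfies $\Pi P=P$ and $\Pi P^H=(P\Pi)^H=\Pi$. Hence $\Pi(P+P^H-I)=P$.

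So $V_j$ spans the range of $P_j$. These ranges are complementary invariant subspaces, which gives $V^{-1}BV=\bigoplus_j B_j$. They are mutually orthogonal if $B$ is Hermitian. The statements about the spectra follow from $a_{j-1}<\theta_j<a_j$.

Let $X$ be an eigenbasis of $B$ with singular values in $[1,\kappa]$. Let $X_j$ consist of its columns that lie in the range of $P_j$. The singular values of $X_j$ also lie in $[1,\kappa]$. The square matrix $V_j^HX_j$ has the same singular values, and it is an eigenbasis of $B_j$.

\medskip\noindent\textbf{Complexity and stability:}
If $B$ is Hermitian, step 1 uses the probe \eqref{eq:probe}. In step 2, $2L_j-I$ is the polar factor of $\theta_j-B$, which Lemma \ref{lem:newton}(b) computes.

In general, step 1 uses Claim \ref{cl:probe}. On the line $\re z=\theta_j$ we have $\|(z-B)^{-1}\|\le\kappa/\mathrm{dist}(\theta_j,\Sigma)$, which is moderate. So step 2 can apply Claim \ref{cl:halfplane} to $B-\theta_j$.

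Since $\|P_j\|\le\kappa$, Lemma \ref{lem:newton}(a) covers step 3. Each of the five steps thus runs $O(k)$ fast routines of width at most $k^2$ side by side.
\end{proof}

\subsection{Supporting Claims}

These two claims are not needed for Theorem \ref{thm:main}.

\begin{claim}\label{cl:halfplane}
\textbf{Half-plane projector}

\noindent
Let $K\ge1$ be a moderate power of two. Suppose that $\|M\|\le K$, and that $\|(z-M)^{-1}\|\le K$ for all $z\in\ii\R$. Then the spectral projector $P$ of $M$ for the left half-plane has a fast routine of width $k$.
\end{claim}

\begin{proof}
Put $\alpha=2K$ and $C=(\alpha+M)(\alpha-M)^{-1}$. Then $\|C\|\le3$, and $P$ is the spectral projector of $C$ for the open unit disc. Let $\Phi(y)=(I-yC)^{-1}$. For $|y|=1$ and $y\ne-1$, the number $z=\alpha(1-y)/(1+y)$ is imaginary, and
$$
\Phi(y)=\frac{\alpha+z}{2\alpha}\,(\alpha-M)(z-M)^{-1}.
$$
This has norm at most $3K^2$ if $|z|\le\alpha$, and at most $3$ otherwise. Also $\Phi(-1)=(\alpha-M)/(2\alpha)$. Hence $\|\Phi\|\le K_1:=3K^2$ on the unit circle.

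By a Neumann series, $\|\Phi(y)\|\le2K_1$ whenever $\big||y|-1\big|\le\tau:=1/(6K_1)$. So the Laurent coefficients of $\Phi$ on this annulus satisfy $\|\Phi_j\|\le2K_1(1+\tau)^{-|j|}$. On the range of $P$ we have $\Phi(y)=\sum_{j\ge0}y^jC^j$. On its kernel we have $\Phi(y)=-\sum_{j\ge1}y^{-j}C^{-j}$. Thus $\Phi_0=P$.

For $|y|=1$ and any integer $m\ge1$, partial fractions give
\begin{equation}\label{eq:pf}
(I-yC^m)^{-1}=\frac1m\sum_{x^m=y}\Phi(x),\qquad\text{so}\qquad\|(I-yC^m)^{-1}\|\le K_1 .
\end{equation}
In particular $T_m:=(I-C^m)^{-1}$ is the sum of the $\Phi_j$ with $m\mid j$. Therefore
$$
\|T_m-P\|\le\frac{4K_1}{(1+\tau)^m-1}.
$$
This is at most $2^{-t}$ once $m$ exceeds a moderate bound, hence for $m=k^s$ with $s$ constant.

The powers of $C$ may be huge, so we never form them. We start from $T_1=(I-\alpha M^{-1})/2$. Given $T_m$, put $G_y=(1-y)T_m+yI$, which equals $T_m(I-yC^m)$. Partial fractions give
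$$
T_{km}=\frac1k\sum_{y^k=1}(I-yC^m)^{-1}=\frac1k\sum_{y^k=1}G_y^{-1}T_m .
$$
Moreover $G_y^{-1}=\bar yI+(1-\bar y)(I-yC^m)^{-1}$. By \eqref{eq:pf}, both $G_y$ and $G_y^{-1}$ have norm at most $1+2K_1$. So each of the $s$ rounds consists of $k$ parallel calls to Lemma \ref{lem:newton}(a). The roots of unity are precomputed constants of the circuit.
\end{proof}

\begin{claim}\label{cl:probe}
\textbf{Counting eigenvalues near a line}

\noindent
The multiset $\Sigma$ of real parts of the eigenvalues of $B$ has a probe of width $k$.
\end{claim}

\begin{proof}
Round $\kappa$ up to a power of two. Put $\beta=4\kappa^4$ and $\eta=r/\beta$. For real $s$ let $M_s=B-x-\ii s$, and define
$$
\mathcal H=\begin{pmatrix}M_0&\eta I\\ \eta I&-M_0^H\end{pmatrix},
\qquad\text{so that}\qquad
\mathcal H-\ii s=\begin{pmatrix}M_s&\eta I\\ \eta I&-M_s^H\end{pmatrix}.
$$
Exchanging the two block rows of $\mathcal H-\ii s$ gives $\eta I$ plus a skew-Hermitian matrix. Hence $\|(\mathcal H-\ii s)^{-1}\|\le1/\eta$, wherever the eigenvalues of $B$ lie. So Claim \ref{cl:halfplane} computes the spectral projector $P$ of $\mathcal H$ for the left half-plane.

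The integral formula for the sign function reads $I-2P=\frac1\pi\lim_{R\to\infty}\int_{-R}^R(\mathcal H-\ii s)^{-1}ds$. The upper right block of $(\mathcal H-\ii s)^{-1}$ is $\eta(M_s^HM_s+\eta^2)^{-1}$. So the upper right block of $I-2P$ is the Hermitian matrix
$$
W=\frac\eta\pi\int_{\R}(M_s^HM_s+\eta^2)^{-1}\,ds .
$$

Write $B=X\Lambda X^{-1}$ with $I\preceq X^HX\preceq\kappa^2I$. Put $\Lambda_s=\Lambda-x-\ii s$ and $\Delta_s=\Lambda_s^H\Lambda_s+\eta^2$. Then
$$
X^H(M_s^HM_s+\eta^2)X=\Lambda_s^HX^HX\Lambda_s+\eta^2X^HX
$$
lies between $\Delta_s$ and $\kappa^2\Delta_s$. Inverting and integrating, we get
$$
\kappa^{-2}X\Gamma X^H\preceq W\preceq X\Gamma X^H,\qquad
\Gamma=\mathrm{diag}(g_i),\qquad g_i=\frac{\eta}{\sqrt{(\re\lambda_i-x)^2+\eta^2}} .
$$
Sort the $g_i$, and the eigenvalues $\mu_i$ of $W$, in increasing order. The min-max principle gives $\kappa^{-2}g_i\le\mu_i\le\kappa^2g_i$. Consequently
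$$
|\re\lambda_i-x|<\eta\ \Longrightarrow\ \mu_i\ge\frac1{2\kappa^2},
\qquad\qquad
|\re\lambda_i-x|\ge r\ \Longrightarrow\ \mu_i\le\frac1{4\kappa^2}.
$$
Apply Lemma \ref{lem:newton}(c) to $W$, with center $3/(8\kappa^2)$ and radius $1/(8\kappa^2)$. Subtracting the answer from the order of $B$ gives the required integer.
\end{proof}

\section{Parallel Algorithm for $\ASD$}

Throughout this section $N=\Theta(nb)$ and $t=b+\lceil c\log N\rceil$, for a sufficiently large constant $c$. For use in Section \ref{sec:high}, we allow $A$ to be block diagonal for a given partition into intervals. The output $V$ will be block diagonal for the same partition.

\begin{definition}
\textbf{$\rho$-reduction}

\noindent
Let $\rho\le1/2$ be a power of two. A $\rho$-reduction with error $\zeta$ takes a stored block diagonal Hermitian $B$ with $\|B\|\le1$. It returns a refinement of the partition, together with:
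\begin{itemize}
\item a matrix $\tilde Q$ within $\zeta$ of a unitary $Q$, both block diagonal for the old partition;
\item a real diagonal $D$ that is scalar on each new block;
\item a Hermitian $B'$ with $\|B'\|\le1$, block diagonal for the new partition.
\end{itemize}
These must satisfy $\|Q^HBQ-D-\rho B'\|\le\zeta$.
\end{definition}

\begin{mdframed}
\begin{algorithm}\label{alg:main}
Input: a Hermitian $A$ with $\|A\|\le1$, and $\delta=2^{-b}$.
\begin{enumerate}
\item \textbf{Compute parameters:} Let $h$ be least with $\rho^h\le\delta/4$. Let $\zeta$ be a power of two with $8n2^{-t}\le\zeta\le\delta/(100h)$.
\item \textbf{Initialize:} Round $(1-\zeta/2)A$ to a Hermitian $B_0$, so that $\|B_0\|\le1$ and $\|A-B_0\|\le\zeta$.
\item \textbf{Reduce:} For $\ell=0,\dots,h-1$, apply a $\rho$-reduction with error $\zeta$ to $B_\ell$. Call the results $\tilde Q_\ell$, $D_\ell$ and $B_{\ell+1}$.
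\item \textbf{Collect:} Return $V=\tilde Q_0\cdots\tilde Q_{h-1}$ and $\Lambda=\sum_{\ell<h}\rho^\ell D_\ell$, rounding after each operation.
\end{enumerate}
\end{algorithm}
\end{mdframed}

\begin{lemma}\label{lem:correct}
Algorithm \ref{alg:main} solves $\ASD(A,\delta)$.
\end{lemma}

\begin{proof}
Put $\Lambda_\ell=\sum_{j<\ell}\rho^jD_j$ and $A_\ell=\Lambda_\ell+\rho^\ell B_\ell$. The matrix $\Lambda_\ell$ is scalar on the blocks of $B_\ell$, so it commutes with $Q_\ell$. Hence $\|Q_\ell^HA_\ell Q_\ell-A_{\ell+1}\|\le\rho^\ell\zeta$. For the unitary $Q=Q_0\cdots Q_{h-1}$ this gives
$$
\|Q^HAQ-\Lambda_h\|\le3\zeta+\rho^h .
$$
Rounding gives $\|\Lambda-\Lambda_h\|\le h\zeta$ and $\|V-Q\|\le(1+2\zeta)^h-1\le\delta/25$. Therefore $\|A-Q\Lambda Q^H\|\le\delta/3$, and in particular $\|\Lambda\|\le2$. It follows that $\|V^HV-I\|\le3\delta/25$ and $\|A-V\Lambda V^H\|\le\delta/3+6\delta/25$.
\end{proof}

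Let $\mathcal P(a)$ denote the statement of Theorem \ref{thm:main}, for every $\eps>0$ and with the block convention above, but with size $O(n^{\omega+\eps}b^{1+a+\eps})$. The next lemma already proves the theorem for $\delta=1/\poly(n)$.

\begin{lemma}\label{lem:base}
$\mathcal P(1)$ holds.
\end{lemma}

\begin{proof}
\textbf{Correctness:}
We build a $\rho$-reduction with $\rho=4/k$. Apply ${\rm Split}$ to all blocks of $B$, taking the stored matrix as the exact input. By Theorem \ref{thm:split}, the exact transformation is unitary and the exact blocks satisfy $\|B_j-a_j\|\le2/k$. Let $\tilde B_j$ be the Hermitian parts of the computed blocks. Put
$$
D=\bigoplus a_jI,\qquad B'=\rho^{-1}\bigoplus(\tilde B_j-a_j).
$$
The error of ${\rm Split}$ is a moderate multiple of $2^{-t}$. Since $h$ and $k$ are moderate, for large $c$ this error is at most some admissible $\zeta\le2/k$. Then $\|B'\|\le1$.

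\medskip\noindent\textbf{Run time:}
There are $h=O(1+b/\log N)$ reductions. Each has $O(\log N)$ layers of width $k^3$. By \eqref{eq:layer}, the depth is $O(h\log^2N)=O((b+\log n)\log(nb))$. The size is
$$
h\,k^3\,n^{\omega+\gamma}\,t\log^{O(1)}N=O(n^\omega b^2N^{5\gamma}).
$$
Take $\gamma\le\eps/5$.
\end{proof}

\subsection{High Accuracy}\label{sec:high}

To lower the dependence of the size on $b$, we do most of the work at a smaller precision.

\begin{lemma}\label{lem:boot}
For $0<a\le1$, $\mathcal P(a)$ implies $\mathcal P(2a/(2+a))$.
\end{lemma}

\begin{proof}
We may assume $b\ge c_0\log^3n$ for a large constant $c_0$. Otherwise powers of $b$ are absorbed by $n^\eps$. Put
$$
q=b^{a/(2+a)}\le b^{1/3},\qquad u=\lceil b/q\rceil\ge b^{2/3},\qquad\rho=2^{-u}.
$$
Then $\log N=O(b^{1/3})$. For large $c_0$ we also have $8u\le b$ and $\rho\le N^{-2}$. We build a $\rho$-reduction and use it in Algorithm \ref{alg:main}.

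\medskip\noindent\textbf{Correctness:}
Use $\mathcal P(a)$ to find an $\ASD(B,\rho^8)$, say $(V,\Lambda)$. Permute the columns so that $\Lambda$ is sorted within each old block. Conjugating $B$ by the polar factor of $V$ gives a matrix $\Lambda+F$ with $\|F\|_F=O(\sqrt n\rho^8)\le\rho^7/4$. Refine the partition by cutting wherever consecutive entries of $\Lambda$ differ by more than $\rho^2$.

Let $F_o$ be the part of $F$ outside the new diagonal blocks, and let $f=\|F_o\|_F$. Put $S_{ij}=(F_o)_{ij}/(\lambda_j-\lambda_i)$ if $i,j$ lie in different new blocks of the same old block, and $S_{ij}=0$ otherwise. Then $S$ is skew-Hermitian, $\|S\|_F\le f/\rho^2$, and $\Lambda S-S\Lambda=-F_o$. The polar factor $U$ of $I+S$ satisfies $\|U-I-S\|_F=O(\|S\|_F^2)$. As long as $\|F\|_F\le\rho^7$, we get
$$
U^H(\Lambda+F)U=\Lambda+(F-F_o)+E,\qquad
\|E\|_F=O\big(\|F\|_F\|S\|_F+\|S\|_F^2\big)=O(\rho^3f)\le\rho f .
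$$

Repeat this step $J=\lceil t/u\rceil=O(q)$ times, with $\Lambda$ and the partition fixed. Each time we take the stored Hermitian matrix as exact. By Lemma \ref{lem:newton}(b), each polar factor and each conjugation, including the first, is computed with Frobenius error at most $\zeta'=N^{O(1)}2^{-t}$. For large $c$ we have $(J+1)\zeta'\le2^{-b}\le\rho^8$. One step replaces $f$ by at most $\rho f+\zeta'$, and increases $\|F\|_F$ by at most the same amount. So $\|F\|_F\le\rho^7$ throughout, and at the end $f\le3\zeta'$.

Let $\tilde Q$ be the product of the computed polar factors. On each new block let $D$ equal the first entry of $\Lambda$ there. Put $B'=(\Lambda-D+F-F_o)/\rho$, so that $\|B'\|\le n\rho+\rho^6\le1$. The error of the reduction is $O(J\zeta')$, which is admissible for large $c$.

\medskip\noindent\textbf{Run time:}
There are $h=O(q)$ reductions. Each makes one call with $8u$ bits of accuracy, of depth $O(u\log N)$. Sorting is done by comparing all pairs. Each of the $O(q)$ correction steps takes $O(\log N)$ layers of width $1$ and $n^2$ parallel divisions. By Newton's method a division has depth $O(\log^2t)$ and size $t\log^{O(1)}t$. The correction steps of one reduction thus have depth $O(q\log^2N)=O(u\log N)$.

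The total depth is $O(qu\log N)=O(b\log N)$. The total size is
$$
O\big(n^{\omega+\eps}\,b^{\eps}\,(qu^{1+a}+q^2b)\big)=O\big(n^{\omega+\eps}\,b^{1+2a/(2+a)+\eps}\big). \qedhere
$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Start from Lemma \ref{lem:base}. Each use of Lemma \ref{lem:boot} increases $1/a$ by $1/2$. After constantly many uses we have $a\le\eps/2$. Apply $\mathcal P(a)$ with $\eps/2$ in place of $\eps$.
\end{proof}

\section{Non-Hermitian Matrices}

\subsection{Proof of Theorem \ref{thm:general}}

\begin{proof}
Take $N=\Theta(n\kappa/\delta)$, so that $\kappa$ and $1/\delta$ are moderate. We describe a fast routine of width $k^3$ in terms of exact matrices.

\medskip\noindent\textbf{Diagonalization:}
Put $r_\ell=(2/k)^\ell$. At level $\ell$ we have a list of $\kappa$-diagonalizable blocks $B$ of norm at most $1$. Each has a short real center $a$, and the real parts of its eigenvalues are within $r_\ell$ of $a$. At level $0$ the only block is $A$, with center $0$.

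Apply ${\rm Split}$ to all the matrices $(B-a)/r_\ell$. By Theorem \ref{thm:split}, the blocks $V_j^HBV_j$ with centers $a+r_\ell a_j$ form level $\ell+1$. Stop at a constant level $s$ with $r_s\le\delta/(4\kappa)$. Then run $s$ more levels in the same way on the blocks $-\ii B$, starting again from center $0$. This locates the imaginary parts.

Let $V$ be the product of the $2s$ transformations. The final blocks have disjoint spectra. Each block column of $V$ is a product of isometries, so it is an orthonormal basis of a spectral subspace of $A$. Write $A=X\Lambda X^{-1}$, and order the columns of $X$ according to these subspaces. Then $X=VR$ with $R$ block diagonal. Each block of $R$ has the singular values of a set of columns of $X$, and these lie in $[1,\kappa]$. Hence
$$
\|V\|=\|XR^{-1}\|\le\kappa,\qquad\|V^{-1}\|=\|RX^{-1}\|\le\kappa .
$$
Let $D$ be scalar on each final block, with its two centers as real and imaginary parts. Then $D$ commutes with $R$, so
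$$
\|A-VDV^{-1}\|=\|X(\Lambda-D)X^{-1}\|\le\sqrt2\,\kappa r_s\le\delta/2 .
$$

\medskip\noindent\textbf{Schur form:}
Apply the positive definite case of Lemma \ref{lem:congruence} to $V^HV\succeq\kappa^{-2}I$. This gives $(VZ)^H(VZ)=\Delta$. The polar factor of $VZ$ is therefore the unitary $Q=VZ\Delta^{-1/2}$. Since $Z\Delta^{-1/2}$ is upper triangular, so is
$$
T=Q^HVDV^{-1}Q=(Z\Delta^{-1/2})^{-1}D\,(Z\Delta^{-1/2}).
$$
Moreover $\|A-QTQ^H\|\le\delta/2$. Both $Q$ and $T$ are computed using Lemma \ref{lem:newton}.

\medskip\noindent\textbf{Run time and stability:}
We have composed constantly many fast routines. So the computed $V,Q,T$ are within a moderate multiple of $2^{-t}$ of exact ones. This remains true after we set the strictly lower part of the computed $T$ to zero. As $V^{-1}$ is moderate, some $t=O(\log N)$ gives all the stated inequalities. By \eqref{eq:layer}, the depth is $O(\log^2N)$ and the size is $O(n^\omega N^{5\gamma})$. Take $\gamma\le\eps/5$.
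\end{proof}

\subsection{Proof of Corollary \ref{cor:all}}

\begin{proof}
We use the area argument of \cite{BKMS21}, with uniform noise in place of Gaussian noise. Let $\sigma$ be a power of two in $(\delta/(8n),\delta/(4n)]$. Let the real and imaginary parts of the entries of $E$ be independent and uniform on $[-\sigma,\sigma]$. Then $\|E\|\le\delta/2$. Almost surely $A'=A+E$ has simple eigenvalues $\lambda_i$, with spectral projectors $P_i$.

For $0<r<1$, let $\Omega_r$ be the set of $z$ for which $z-A'$ has a singular value below $r$. It lies in the disc $|z|\le3$. If $z\in\Omega_r$, some column of $z-A'$ is within $\sqrt n\,r$ of the span of the others. Fix a column and condition on the other columns. A unit vector orthogonal to them has a coordinate of modulus at least $n^{-1/2}$. Given also the rest of the fixed column, the event confines the entry in that coordinate to a disc of radius $nr$. A union bound over the columns gives
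$$
\Pr(z\in\Omega_r)\le\frac{\pi n^3r^2}{4\sigma^2}.
$$

Near $\lambda_i$ we have $\|(z-A')^{-1}\|=\|P_i\|/|z-\lambda_i|+O(1)$. So $\mathrm{area}(\Omega_r)/r^2\to\pi\sum_i\|P_i\|^2$ as $r\to0$. By Fubini's theorem and Fatou's lemma,
$$
\mathbf E\sum_i\|P_i\|^2\le\frac{9\pi n^3}{4\sigma^2}\le\frac{8n^3}{\sigma^2}.
$$
An eigenbasis $X$ with unit columns has $\|X\|_F^2=n$ and $\|X^{-1}\|_F^2=\sum_i\|P_i\|^2$. By Markov's inequality, $A'$ is $\kappa$-diagonalizable with $\kappa^2=8n^5/\sigma^2$, except with probability $1/n$.

Apply Theorem \ref{thm:general} to $A'/2$ with accuracy $\delta/4$, and double $D$ and $T$. Here $n\kappa/\delta$ is polynomial in $n/\delta$, so rescaling $\eps$ gives the stated bounds. By Definition \ref{def:fast}, the routine needs only the first $O(\log(n/\delta))$ binary digits of each entry of $E$. These are independent fair bits.
\end{proof}

\end{document}
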